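\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Bondy--Erd\H{o}s formula for odd cycles of polynomial length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture attributed to Bondy and Erd\H{o}s states that the $q$-colour Ramsey number of an odd cycle of length $n>3$ is $2^{q-1}(n-1)+1$. It fails when $q$ is large compared with $n$. Jenssen and Skokan proved it when $n$ is large compared with $q$, by an argument which gives no effective bound on $n$. We prove that the formula holds as soon as $n$ exceeds a fixed polynomial in $q$.
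\end{abstract}

\maketitle

\section{Introduction}
Let $R_q(C_n)$ be the least $N$ such that every $q$-edge-colouring of $K_N$ contains a monochromatic cycle of length $n$. If we start from a monochromatic $K_{n-1}$ and repeatedly join two copies of the current colouring in a new colour, we see that $R_q(C_n)>2^{q-1}(n-1)$ for odd $n$. A conjecture attributed to Bondy and Erd\H{o}s~\cite{BE} asserts that
\begin{equation}\label{eq:BE}
R_q(C_n)=2^{q-1}(n-1)+1
\end{equation}
for every odd $n>3$. This is classical for two colours. For three colours and large $n$ it was proved asymptotically by \L uczak~\cite{Luczak} and exactly by Kohayakawa, Simonovits and Skokan~\cite{KSS}. For fixed $q$, \L uczak, Simonovits and Skokan~\cite{LSS} obtained the upper bound $q2^qn+o(n)$, and Jenssen and Skokan~\cite{JS} then proved \eqref{eq:BE} for all sufficiently large odd $n$. Their proof combines the regularity lemma with a compactness argument and, as they point out, gives no effective bound on how large $n$ has to be.

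Some condition on $n$ is necessary. Day and Johnson~\cite{DJ} disproved \eqref{eq:BE} for every fixed $n$ and large $q$. In that range $R_q(C_n)$ is in fact superexponential in $q$, as Steiner~\cite{Steiner} showed by extending a construction of OpenAI for triangles. What remains of the conjecture is the following question.

\begin{problem}\label{prob}
Let $n_0(q)$ be the least odd integer such that \eqref{eq:BE} holds for all odd $n\ge n_0(q)$. How large is $n_0(q)$?
\end{problem}

Problem~\ref{prob} is tied to a question of Erd\H{o}s and Graham~\cite{EG}, who asked for the least $L(q)$ such that every $q$-edge-colouring of $K_{2^q+1}$ has a monochromatic odd cycle of length at most $L(q)$. If a colouring of $K_{2^q+1}$ has no monochromatic odd cycle of length at most $n$, then replacing each vertex by a $K_{n-1}$ in a new colour refutes \eqref{eq:BE} for $q+1$ colours. Hence $n_0(q+1)\ge L(q)$. Day and Johnson~\cite{DJ} proved that $L(q)\ge 2^{\Omega(\sqrt{\log q})}$. Gir\~ao and Hunter~\cite{GH} proved that $L(q)\le 2^q/q^{1-o(1)}$, and Janzer and Yip~\cite{JY} improved this to $O(q^{3/2}2^{q/2})$.

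Our main result is that $n_0(q)$ grows at most polynomially.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that
\[R_q(C_n)=2^{q-1}(n-1)+1\]
for every $q\ge 2$ and every odd $n\ge Cq^{72}$.
\end{theorem}

In this range the cycle may have length polylogarithmic in the order of the host graph. An extremal colouring then contains exponentially many monochromatic cliques, and an estimate with polynomially small relative error cannot determine their number. We therefore separate the exact part of the argument from the approximate part. We first remove all sets which resemble the cliques of an extremal colouring. A linear algebra argument (Lemma~\ref{lem:rank}, which by itself gives $L(q)=O(q^4)$) shows, with no error term, how much room they leave for the set $Z$ of remaining vertices. We then analyse $Z$ by a local version of the quadratic edge count of Jenssen and Skokan, arranged so that every error is small compared with $|Z|$, however small $Z$ may be. This produces one more clique inside $Z$, which is a contradiction. The regularity lemma is not used.

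\section{Preliminary lemmas}

Throughout this section $t$ is a sufficiently large integer, $\theta\coloneqq t^{-10}$, and $n\ge t^{72}$ is odd. The length of a path or walk is its number of edges. We write $d(H)$ for the average degree of a graph $H$, and $\vol(X)$ for the sum of the degrees of the vertices in $X$. We shall often use that an odd closed walk contains an odd cycle.

The first lemma is a variant of the ball-growing argument in \cite[Lemma~2.1]{GH}.

\begin{lemma}\label{lem:balls}
Let $G$ be a graph, let $W\subset V(G)$ have size at most $2^t$, let $s\in\mathbb N$ and let $0<\eta\le 1$. Then there are subsets of $W$, at pairwise distance greater than $s$ and of total size at least $|W|/(1+\eta)$, each of which lies in a ball of radius at most $st/\eta$.
\end{lemma}
\begin{proof}
Pick $x\in W$ and let $U_j$ be the set of vertices of $W$ within distance $js$ of $x$. Take the least $j\ge0$ with $|U_{j+1}|\le(1+\eta)|U_j|$. Then $2^{\eta j}\le(1+\eta)^j\le|U_j|\le 2^t$, so $j\le t/\eta$. Make $U_j$ one of our sets, remove $U_{j+1}$ from $W$ (but not from $G$), and repeat until $W$ is empty.
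\end{proof}

For an edge $e$ of a graph, let $\tau(e)$ be the length of a shortest odd cycle through $e$, with $\tau(e)=\infty$ if there is none.

\begin{lemma}\label{lem:ear}
If $e$ and $f$ lie on a common cycle of length $\ell$, then $\tau(f)\le\tau(e)+\ell$.
\end{lemma}
\begin{proof}
Let $O$ be a shortest odd cycle through $e$, and suppose it does not contain $f$. The given cycle meets $O$ in at least two vertices, so it has a subpath through $f$ which meets $O$ exactly in its two distinct ends. One of the two arcs of $O$ completes this path to an odd cycle.
\end{proof}

Call a vertex set $K$ a \emph{near-clique} if $|K|\ge0.99n$ and every vertex of $K$ is non-adjacent to at most $0.01n$ other vertices of $K$. Its \emph{closure} $K^+$ is the set of all vertices with at least $0.03n$ neighbours in $K$. Note that $K\subset K^+$.

\begin{lemma}\label{lem:closure}
If $K$ is a near-clique in a $C_n$-free graph, then $|K^+|\le n-1$.
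\end{lemma}
\begin{proof}
We use the theorem of P\'osa~\cite{Posa} that in a graph with $m\ge3$ vertices and minimum degree at least $(m+j)/2$, any $j$ disjoint edges lie on a Hamilton cycle. The case $j=0$ shows that $|K|<n$. If $|K^+|\ge n$, choose $j\coloneqq n-|K|\le0.01n$ vertices of $K^+\setminus K$, and greedily give them disjoint pairs of neighbours in $K$. Add these pairs as edges and take a Hamilton cycle of $K$ through them. Inserting the chosen vertices gives a $C_n$.
\end{proof}

Next we show that in a $C_n$-free graph, the edges lying on short odd cycles obey essentially the Erd\H{o}s--Gallai bound. We need a way of finding paths of a prescribed length.

\begin{lemma}\label{lem:connect}
Let $H$ be a bipartite graph with at most $2^t$ vertices and minimum degree at least $n/5$, in which $e(X,X^c)\ge t^{-12}\min\{\vol(X),\vol(X^c)\}$ for all $X\subset V(H)$. Let $u\ne v$ be vertices, let $F$ be a set of at most $2t^{28}$ vertices, and let $\ell\in[t^{28},3t^{28}]$ be an integer with the parity of $\dist(u,v)$. Let $R$ contain each vertex independently with probability $t^{-13}$. Then, with probability at least $1-8^{-t}$, there is a $u$--$v$ path of length $\ell$ with interior in $R\setminus F$.
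\end{lemma}
\begin{proof}
Put $d\coloneqq n/5$. Let $P$ be the transition matrix of the simple random walk on $H$, and let $\pi$ be its stationary distribution, so that $\pi\ge4^{-t}$ everywhere. By Cheeger's inequality~\cite{SJ} and the symmetry of the spectrum, all eigenvalues of $P$ except for the simple eigenvalues $\pm1$ have modulus at most $1-t^{-24}/2$. Hence $\pi(y)\le P^j(x,y)\le3\pi(y)$ whenever $j\ge t^{26}$ has the parity of $\dist(x,y)$.

Let $W=(W_0,\dots,W_\ell)$ be the random walk from $u$ conditioned on $W_\ell=v$. If $b-a\ge t^{26}$, then these bounds and reversibility show that the joint law of $(W_0,\dots,W_a)$ and $(W_\ell,\dots,W_b)$ is pointwise at most three times the law of two independent unconditioned walks from $u$ and $v$. Any set of at most $2t$ positions misses some such interval $(a,b)$. So two given positions of $W$ coincide with probability at most $3/d$, and $j\le2t$ given interior positions are occupied by given vertices with probability at most $3d^{-j}$. For $j>2t$, the latter probability is at most $d^{-j}/P^\ell(u,v)\le 4^td^{-j}\le(2/d)^j$. Writing $W^\circ$ for the set of interior vertices, we get
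\[\mathbb P(J\subset W^\circ)\le3(2\ell/d)^{|J|}\qquad\text{for every }J\subset V(H).\]
In particular, with probability at least $1/2$ the walk $W$ is a path with $W^\circ\cap F=\emptyset$. Call such paths good.

Let $R_0$ contain each vertex independently with probability $p\coloneqq t^{-15}$, and let $S$ be the sum of $p^{1-\ell}\,\mathbb P(W=w)$ over the good paths $w$ with $w^\circ\subset R_0$. Then $\mathbb ES\ge1/2$, while
\begin{align*}
\mathbb ES^2\le\max_w\mathbb E\,p^{-|w^\circ\cap W^\circ|}
&\le\max_w\sum_{J\subset w^\circ}p^{-|J|}\,\mathbb P(J\subset W^\circ)\\
&\le3\exp\big(2\ell^2/(pd)\big)\le3e^{90/t}\le4.
\end{align*}
Thus $\mathbb P(S>0)\ge1/16$. We may couple $R$ so that it contains $t^2$ independent copies of $R_0$, so the failure probability is at most $(15/16)^{t^2}\le8^{-t}$.
\end{proof}

We use two results on graphs with $m$ vertices and no path on $n$ vertices. By Erd\H{o}s and Gallai~\cite{EGa}, such a graph has at most $(n-2)m/2$ edges. By Kopylov~\cite{Kopylov} (see also~\cite{BGLS}), if it is connected and $m\ge n$, then its number of edges is at most
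\begin{equation}\label{eq:kopylov}
\max\Big\{\tbinom{n-2}{2}+m-n+2,\ \tbinom{\lceil n/2\rceil}{2}+\big\lfloor\tfrac{n-2}{2}\big\rfloor\big(m-\lceil n/2\rceil\big)\Big\}.
\end{equation}
For $m\le3n$, this is at most $\max\{n^2/2,\ nm/2-n^2/8\}$.

\begin{lemma}\label{lem:sparse}
Let $G$ be a $C_n$-free graph on at most $2^t$ vertices, and let $H$ be a subgraph each of whose edges lies on an odd cycle of $G$ of length at most $t^{17}$.
\begin{enumerate}[(i)]
\item $H$ has an orientation with all out-degrees at most $(1+\theta)n/2$.
\item If $|H|\le3n$ and $d(H)\ge(1-\delta)n$, where $10/t\le\delta\le1/100$, then $H$ has a subgraph with at most $(1+3\delta)n$ vertices and average degree at least $(1-2\delta)n$.
\end{enumerate}
\end{lemma}
\begin{proof}
A graph has an orientation with out-degrees at most an integer $k$ if all its subgraphs have average degree at most $2k$~\cite{Hakimi}. Our hypothesis passes to subgraphs, so for (i) it suffices to prove $d(H)\le(1+\theta/2)n$. In both parts we may therefore assume $d(H)\ge0.9n$.

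Put $\gamma\coloneqq\theta/(4t)$. Choose a subgraph $H_1\subset H$ maximising $\rho\coloneqq e(H_1)/|H_1|^{1+\gamma}$, and let $m\coloneqq|H_1|$. Then $d(H_1)\ge2^{-\gamma t}d(H)\ge(1-\theta/4)d(H)$. From now on volumes are taken in $H_1$. By maximality, the number of edges of $H_1$ meeting a set $X$ is at least
\[\rho m^{1+\gamma}-\rho(m-|X|)^{1+\gamma}\ge\rho m^\gamma|X|.\]
In particular, $H_1$ has minimum degree at least $d(H_1)/2\ge0.4n$. If $|X|\le m/2$, then at most $2^{-\gamma}\rho m^\gamma|X|$ edges lie inside $X$, and so
\begin{equation}\label{eq:expand}
e_{H_1}(X,X^c)\ge(1-2^{-\gamma})\vol(X)/2\ge2t^{-12}\vol(X).
\end{equation}
Let $H'$ be a spanning bipartite subgraph of $H_1$ with as many edges as possible. It contains at least half of the edges between any set and its complement, as otherwise we could switch the sides of all vertices in that set. Hence Lemma~\ref{lem:connect} applies to $H'$.

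Fix an edge $ab$ of $H'$ and an odd cycle $O$ of $G$ through $ab$ of length at most $t^{17}$. Let $R_1,R_2$ be independent random sets as in Lemma~\ref{lem:connect}, and put $s\coloneqq3t^{28}$. Exposing $R_1$ and then $R_2$, and taking union bounds, we find that both of the following hold with probability greater than $1/2$.
\begin{itemize}
\item For each vertex $u\notin V(O)$ of $H_1$, there is an $a$--$u$ path $P_u$ with interior in $R_1\setminus V(O)$, whose length $\ell_u$ is $t^{28}$ or $t^{28}+1$.
\item For each such $u$ and each vertex $v\notin V(O)\cup R_1\cup\{u\}$ of $H_1$, there is a $b$--$v$ path with interior in $R_2\setminus V(O\cup P_u)$, whose length is $s-\ell_u-1$ or $s-\ell_u-(|O|-1)$.
\end{itemize}
In each case the two lengths have opposite parities, so one of them is permitted by the lemma. Let $X\coloneqq R_1\cup R_2\cup(V(O)\cap V(H_1))$. Since $\vol(V(O)\cap V(H_1))\le t^{17}m$, Markov's inequality lets us also assume that $\vol(X)\le10t^{-13}e(H_1)$.

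Joining the two paths by the appropriate arc of $O$, we see that any two vertices of $H_1-X$ are the ends of a path of length $s$ in $G$ which otherwise avoids $H_1-X$. Thus $H_1-X$ has no path of length $n-s$, and in particular no path on $n$ vertices. The Erd\H{o}s--Gallai theorem gives $(1-10t^{-13})d(H_1)\le n$, which proves (i).

For (ii), note that by \eqref{eq:expand} the components of $H_1-X$ with at most $m/2$ vertices have total volume at most $t^{12}\vol(X)/2\le5e(H_1)/t$. Hence a single component $H_2$ has at least $(1-6/t)e(H_1)$ edges, and $d(H_2)\ge(1-2\delta)n$. As $|H_2|\le3n$, we have $e(H_2)>n|H_2|/2-n^2/8$. By \eqref{eq:kopylov}, either $|H_2|<n$ or $e(H_2)\le n^2/2$, and in both cases $|H_2|\le(1+3\delta)n$.
\end{proof}

The last lemma is the source of exactness in Theorem~\ref{thm:main}. Like Janzer and Yip~\cite{JY}, who use the Lov\'asz theta function, we represent each colour geometrically and take a tensor product. We then compare dimensions, in the spirit of Haemers' bound~\cite{Haemers}. The advantage is that linear independence survives a small perturbation.

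\begin{lemma}\label{lem:rank}
Let $q<t$, and let $G_1,\dots,G_q$ be graphs on a set $V$ whose union is complete. If none of them has an odd cycle of length at most $t^4$, then $|V|\le2^q$.
\end{lemma}
\begin{proof}
Suppose not. We may assume that $|V|=2^q+1\le2^t$. Put $\delta\coloneqq17t^{-2}$ and let $G$ be one of the graphs. We shall construct finite-dimensional Hilbert spaces $\mathcal H,\mathcal H'$, a unitary $U$ on $\mathcal H$, and for each $v\in V$ an orthogonal projection $P_v$ on $\mathcal H$ and linear maps $X_v,Y_v\colon\mathcal H\to\mathcal H'$, such that
\begin{enumerate}[(a)]
\item $UP_vU^*=I-P_v$, so that $P_v$ has rank $\frac12\dim\mathcal H$;
\item $X_v^*Y_v=0$, and $X_v^*Y_w=P_vP_w$ whenever $vw\in E(G)$;
\item $\|X_v\|^2\le2\delta$ and $\|Y_v\|^2\le2\delta(t+1)$ in operator norm.
\end{enumerate}

\emph{The projections.} Let $r\coloneqq\lfloor t^4/2\rfloor$ and $\beta\coloneqq2t^{-3}$. Define $f_v\in\mathbb R^V$ by
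\[f_v(x)\coloneqq(-1)^{\dist(v,x)}\big(e^{-\beta\dist(v,x)}-e^{-\beta r}\big)\]
if $\dist(v,x)\le r$, and $f_v(x)\coloneqq0$ otherwise. Let $vw$ be an edge. If one of $\dist(v,x)$ and $\dist(w,x)$ is less than $r$, then they differ by exactly one, since $G$ has no short odd cycle. It follows that $|f_v(x)+f_w(x)|\le2\beta(|f_v(x)|+e^{-\beta r})$ for all $x$. As $\|f_v\|\ge1/2\ge|V|^{1/2}e^{-\beta r}$, we get $\|f_v+f_w\|\le4\beta\|f_v\|$. So the unit vectors $u_v\coloneqq f_v/\|f_v\|$ satisfy $\|u_v+u_w\|\le8\beta$.

Take pairwise anticommuting Hermitian unitary matrices $U$ and $\gamma_x$ ($x\in V$) acting on some space $\mathcal H$, for instance suitable tensor products of Pauli matrices. For $a\in\mathbb R^V$, the matrix $\gamma(a)\coloneqq\sum_xa(x)\gamma_x$ anticommutes with $U$ and satisfies $\gamma(a)^2=\|a\|^2I$. Hence $P_v\coloneqq\frac12(I+\gamma(u_v))$ is an orthogonal projection satisfying (a).

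\emph{The maps.} We use a sparse cover, as in~\cite{AP}. Apply Lemma~\ref{lem:balls} with $s=2$ and $\eta=1$ repeatedly to the vertices not yet covered. After at most $t+1$ rounds we have partitioned $V$ into sets $W_a$, each within distance $2t$ of a vertex $z_a$. Let $N_a$ consist of $W_a$ and its neighbours. The sets $N_a$ from one round are disjoint, so each vertex lies in at most $t+1$ of the $N_a$. For $w\in N_a$ put $\varepsilon_a(w)\coloneqq(-1)^{\dist(w,z_a)}$; adjacent vertices of $N_a$ get opposite signs. The projections $\Pi_{a,\varepsilon}\coloneqq\frac12(I+\varepsilon\gamma(u_{z_a}))$, where $\varepsilon=\pm1$, satisfy
\begin{equation}\label{eq:close}
\|P_w-\Pi_{a,\varepsilon_a(w)}\|\le4\beta(2t+1)\le\delta\qquad(w\in N_a).
\end{equation}

Let $\mathcal H'$ have one summand $\mathcal H\oplus\mathcal H$ for each pair $(a,\varepsilon)$. Writing $\Pi=\Pi_{a,\varepsilon}$, we define the components of $X_v$ and $Y_w$ in this summand to be
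\begin{align*}
\big(\delta^{1/2}\,\Pi P_v,\ \delta^{-1/2}(I-\Pi)P_v\big)&\quad\text{if }v\in W_a\text{ and }\varepsilon_a(v)=\varepsilon,\\
\big(\delta^{-1/2}\,\Pi P_w,\ \delta^{1/2}(I-\Pi)P_w\big)&\quad\text{if }w\in N_a\text{ and }\varepsilon_a(w)=-\varepsilon,
\end{align*}
respectively, and zero otherwise. In these two cases \eqref{eq:close} gives $\|(I-\Pi)P_v\|\le\delta$ and $\|\Pi P_w\|\le\delta$, which implies (c). The only summand used by $X_v$ is not used by $Y_v$, but it is used by $Y_w$ for every neighbour $w$ of $v$. This gives (b).

\emph{The tensor product.} Do this for every $G_i$, marking the resulting objects with a superscript $i$. Let $Q_v\coloneqq\bigotimes_iP_v^i$, and let $\mathcal K$ be the external orthogonal direct sum of the ranges of the $Q_v$. For $T\subset[q]$, define a linear map $\Phi_T$ on $\mathcal K$ by
\[\Phi_T\big((\xi_v)_{v\in V}\big)\coloneqq\sum_{v\in V}\Big(\bigotimes_{i\in T}X_v^i\otimes\bigotimes_{i\notin T}I\Big)\xi_v,\]
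and define $\Psi_T$ in the same way with $Y$ in place of $X$. Put $\Phi\coloneqq\Phi_\emptyset=\Psi_\emptyset$. We have
\begin{equation}\label{eq:identity}
\sum_{T\subset[q]}(-1)^{|T|}\Phi_T^*\Psi_T=I.
\end{equation}
Indeed, the $(v,w)$ block of the left side is $\bigotimes_iP_v^i\big(I-(X_v^i)^*Y_w^i\big)P_w^i$. By (b) this is $Q_v$ if $v=w$, and it vanishes if $v\ne w$, because $vw$ is an edge of some $G_i$.

Let $S_T\coloneqq\sum_v\bigotimes_{i\notin T}P_v^i$. By (c), $\Phi_T\Phi_T^*\preceq(2\delta)^{|T|}I\otimes S_T$ in the positive semidefinite order. By (a), the operator $I\otimes S_T$ on $\bigotimes_i\mathcal H^i$ is a sum of $2^{|T|}$ unitary conjugates of $\sum_vQ_v=\Phi\Phi^*$. Therefore $\|\Phi_T\|^2\le(4\delta)^{|T|}\|\Phi\|^2$, and similarly $\|\Psi_T\|^2\le(4\delta(t+1))^{|T|}\|\Phi\|^2$. Since $4\delta\sqrt{t+1}\le1/(5t)$, it follows from \eqref{eq:identity} that
\[\|I-\Phi^*\Phi\|\le\Big(\big(1+\tfrac1{5t}\big)^q-1\Big)\|\Phi\|^2\le\tfrac14\|\Phi\|^2.\]
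This gives first $\|\Phi\|^2\le4/3$, and then $\|I-\Phi^*\Phi\|\le1/3$. So $\Phi\colon\mathcal K\to\bigotimes_i\mathcal H^i$ is injective. But $\dim\mathcal K=2^{-q}|V|\dim\bigotimes_i\mathcal H^i$, a contradiction.
\end{proof}

\section{Proof of main theorem}

The lower bound was given in the introduction. Let $V$ be a set of $2^{q-1}(n-1)+1$ vertices, and suppose that the complete graph on $V$ is $q$-edge-coloured with no monochromatic $C_n$. Put $t\coloneqq\lfloor n^{1/72}\rfloor$ and $\theta\coloneqq t^{-10}$. If $C$ is large enough, then $t$ is large, $q\le t/2$ and $|V|\le2^t$. Asymptotic notation refers to $t\to\infty$ and is uniform in everything else. For an edge $e$, the quantity $\tau(e)$ is computed in the colour class of $e$. An $i$-neighbour is a neighbour in colour $i$.

\subsection*{Removing the blocks}
A \emph{block} of colour $i$ is a near-clique $K$ in colour $i$ with the following property: for every colour $j\ne i$ there is a set $Y$ of at most $n$ vertices, disjoint from $K$, in which every vertex of $K$ has at least $0.9n$ $j$-neighbours. Any two vertices of $K$ then have at least $0.8n$ common $j$-neighbours in $Y$. The closure $K^+$ is taken in colour $i$.

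A vertex $v\notin K$ is \emph{attached} to $K$ in colour $j$ if $j\ne i$ and $v$ has at least $n/t^2$ $j$-neighbours in $K$. Every vertex outside $K^+$ is attached to $K$ in some colour.

\begin{claim}\label{cl:attach}
Let $v$ be attached to a block $K$ in colour $j$. Then every edge $e$ of colour $j$ from $v$ to $K$ has $\tau(e)>t^{17}$. Moreover, $v$ is joined to every $x\in K$ by a walk of length three in colour $j$, all of whose edges have $\tau>t^{17}$.
\end{claim}
\begin{proof}
Let $Y$ be the set for colour $j$. Suppose that $O$ is an odd cycle of colour $j$ and length at most $t^{17}$ through an edge $vu$ with $u\in K$. Choose a $j$-neighbour $u'\in K\setminus V(O)$ of $v$. Using common neighbours, we can greedily build a $u'$--$u$ path of colour $j$ and of even length $n-|O|$, which alternates between $K$ and $Y$ and meets $O$ only in $u$. Together with $vu'$ and $O-vu$ it forms a $C_n$. This proves the first statement.

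At most $0.1n|K|$ pairs between $K$ and $Y$ do not have colour $j$, so all but at most $0.2n$ vertices of $Y$ are attached to $K$ in colour $j$. Let $u\in K$ be a $j$-neighbour of $v$, and let $y\in Y$ be a common $j$-neighbour of $u$ and $x$ which is attached in colour $j$. By the first statement, the walk $vuyx$ is as required.
\end{proof}

Choose a maximal sequence of blocks $K_1,\dots,K_b$, possibly empty, in which each block is disjoint from the closures of the earlier ones. Put
\[Z\coloneqq V\setminus(K_1^+\cup\dots\cup K_b^+).\]
Our aim is to find a block inside $Z$, which will contradict maximality. In each $K_a$, fix two vertices joined by an edge in the colour of the block, and call them its \emph{representatives}.

\subsection*{Coordinates}
By Lemma~\ref{lem:sparse}(i), at most $tn|Z|$ edges inside $Z$ have $\tau\le t^{17}$. Hence there is an integer $g\in[t^{16},2t^{16}]$ such that
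\begin{equation}\label{eq:border}
\text{at most }\theta n|Z|\text{ edges }e\text{ inside }Z\text{ satisfy }g<\tau(e)\le g+4.
\end{equation}
Call an edge $e$ \emph{short} if $\tau(e)\le g$, and \emph{long} otherwise. Let $B_i$ be the graph on $V$ formed by those edges of colour $i$ which are long or join the two representatives of a block. The latter edges form a matching, so every cycle of $B_i$ has a long edge. Thus $B_i$ has no odd cycle of length at most $g$.

Apply Lemma~\ref{lem:balls} to $B_i$ with $W=Z$, $s=3t^4$ and $\eta=\theta$. Each of the resulting sets lies within distance $3t^{15}$ of a centre $z$, and for $v$ in this set we put $\sigma_i(v)\coloneqq(-1)^{\dist(v,z)}$, the distance being taken in $B_i$. Let $Z_0$ be the set of vertices at which all the $\sigma_i$ are defined, so that $|Z_0|\ge(1-t\theta)|Z|$. Since $6t^{15}+3t^4\le g$, any $u,v\in Z_0$ which are joined in $B_i$ by a walk of length $\ell\le3t^4$ satisfy
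\begin{equation}\label{eq:parity}
\sigma_i(u)\sigma_i(v)=(-1)^\ell.
\end{equation}
We call the elements of $\{-1,1\}^q$ \emph{cells}, and use the Hamming distance between them. Each $v\in Z_0$ has a cell $\sigma(v)\coloneqq(\sigma_1(v),\dots,\sigma_q(v))$, and we write $Z_\omega\coloneqq\{v\in Z_0:\sigma(v)=\omega\}$.

For each colour $i$, define a graph $\Gamma_i$ whose vertices are the cells and the representatives, as follows.
\begin{itemize}
\item Two cells are adjacent if they differ in coordinate $i$.
\item Two representatives are adjacent if they are joined by a walk of length one or three in $B_i$.
\item A representative $x$ and a cell $\omega$ are adjacent if $B_i$ has a walk of length three from $x$ to some $v\in Z_0$ with $\sigma_i(v)=\omega_i$.
\end{itemize}
Every cycle of length at most $t^4$ in $\Gamma_i$ is even. Indeed, if it contains no cell, then it yields a closed walk in $B_i$ of the same parity and of length at most $3t^4$. Otherwise, cut the cycle at its cells. A segment of length $\ell$ from $\omega$ to $\omega'$ satisfies $\omega_i\omega'_i=(-1)^\ell$, by definition if $\ell=1$ and by \eqref{eq:parity} if $\ell>1$. Multiplying over the segments shows that the cycle is even.

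Let $\Omega$ be the set of cells which are adjacent to all representatives in $\bigcup_i\Gamma_i$. Any two representatives are adjacent in this union. This is clear if they belong to the same block, and otherwise it follows from Claim~\ref{cl:attach}, since the later one is attached to the earlier block. Any two cells are adjacent as well, so Lemma~\ref{lem:rank} gives $2b+|\Omega|\le2^q$. By Lemma~\ref{lem:closure}, $|Z|\ge|V|-b(n-1)$. Therefore
\begin{equation}\label{eq:room}
Z\ne\emptyset\qquad\text{and}\qquad|Z|\ge\tfrac12(n-1)|\Omega|.
\end{equation}

For each cell $\omega\notin\Omega$, fix a block $K(\omega)$ among $K_1,\dots,K_b$ which has a representative not adjacent to $\omega$ in $\bigcup_i\Gamma_i$. By Claim~\ref{cl:attach},
\begin{equation}\label{eq:blocked}
\text{if }v\in Z_0\text{ is attached to }K(\omega)\text{ in colour }j\text{, then }\sigma_j(v)\ne\omega_j.
\end{equation}
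Every $v\in Z_0$ is attached to $K(\omega)$ in some colour, so it follows that $\sigma(v)\in\Omega$.

\subsection*{Spreading the vertices over the cells}
By Lemma~\ref{lem:sparse}(i), we may orient the short edges inside $Z$ so that every vertex has out-degree at most $(1+\theta)n/2$ in each colour. By \eqref{eq:parity}, all edges inside a set $Z_\omega$ are short. Hence $|Z_\omega|\le q(1+\theta)n+1\le tn$, and
\begin{equation}\label{eq:crude}
|Z|\le2|Z_0|\le2tn|\Omega|.
\end{equation}
Two vertices of $Z_0$ are \emph{near} if their cells are at distance at most four. At most $t^5n$ vertices are near a given one. A colour $i$ is \emph{free} at $v\in Z_0$ if at least $\theta n$ short edges of colour $i$ are directed from $v$ to vertices near $v$. Let $F(v)$ be the set of colours free at $v$, and let $w(v)\coloneqq|F(v)|$.

\begin{claim}\label{cl:free}
Fix a cell $\omega$ and a colour $i$. Among the vertices of $Z_\omega$ at which $i$ is free,
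\begin{enumerate}[(i)]
\item fewer than $t^{16}$ are attached in colour $i$ to any given block $K_a$;
\item fewer than $t^{16}$ are joined to any given vertex $u$ by an edge $e$ of colour $i$ with $\tau(e)>g+4$.
\end{enumerate}
\end{claim}
\begin{proof}
Since $t^{16}\theta n>t^5n$, among any $t^{16}$ such vertices there are two, say $v$ and $v'$, which send short edges of colour $i$ to the same vertex $z\in Z$. In (ii), the cycle $uvzv'$ and Lemma~\ref{lem:ear} then give $\tau(uv)\le g+4$, a contradiction. In (i), choose distinct $i$-neighbours $u,u'\in K_a$ of $v$ and $v'$ respectively, and a common $i$-neighbour $y\notin\{v,v',z\}$ of $u$ and $u'$. The cycle $uvzv'u'y$ gives $\tau(uv)\le g+6$, contradicting Claim~\ref{cl:attach}.
\end{proof}

For $v\in Z_0$, let $A(v)$ be the set of cells obtained from $\sigma(v)$ by changing at most two coordinates, all of them in $F(v)$. Thus $|A(v)|=1+w(v)+\binom{w(v)}2$. Two changes will be enough for our count, and allowing no more ensures that each vertex interacts with only polynomially many cells.

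Let $Z_1\coloneqq\{v\in Z_0:A(v)\subset\Omega\}$. Suppose that $v\in Z_\omega$ and $\omega'\in A(v)\setminus\Omega$. By \eqref{eq:blocked}, $v$ is attached to $K(\omega')$ in one of the at most two colours in which $\omega$ and $\omega'$ differ, and these are free at $v$. Summing Claim~\ref{cl:free}(i) over $\omega\in\Omega$, over $\omega'$ and over these colours, we get $|Z_0\setminus Z_1|\le2t^{18}|\Omega|$. By \eqref{eq:room},
\begin{equation}\label{eq:Z1}
|Z_1|\ge(1-2t\theta)|Z|.
\end{equation}

Call a near pair of distinct vertices of $Z_1$ \emph{exceptional} if it is a long edge whose colour is free at one of its ends, or a short edge whose colour is not free at its tail. By \eqref{eq:border} and Claim~\ref{cl:free}(ii), there are at most $\theta n|Z|+t^{21}|Z|$ pairs of the first kind. There are at most $q\theta n|Z|$ of the second kind. So at most $t\theta n|Z|$ pairs are exceptional.

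We now spread each $v\in Z_1$ uniformly over $A(v)$. For $\omega\in\Omega$ and $u,v\in Z_1$, put
\[x(\omega)\coloneqq\sum_{v\in Z_1:\ \omega\in A(v)}\frac1{|A(v)|},\qquad\kappa(u,v)\coloneqq\frac{|A(u)\cap A(v)|}{|A(u)||A(v)|}\le\frac1{|A(v)|}.\]
Let $r(v)$ be the sum of $\kappa(u,v)$ over all short edges directed from $v$ to some $u\in Z_1$ whose colour is free at $v$. If $u\ne v$ and $\kappa(u,v)>0$, then $u$ and $v$ are near. If in addition $uv$ is long, of colour $i$ say, then $\sigma_i(u)\ne\sigma_i(v)$, so $i\in F(u)\cup F(v)$ and the pair is exceptional. Consequently
\begin{equation}\label{eq:second}
\sum_{\omega\in\Omega}x(\omega)^2=\sum_{u,v\in Z_1}\kappa(u,v)\le|Z|+2t\theta n|Z|+2\sum_{v\in Z_1}r(v).
\end{equation}

Define the \emph{deficit} of $v$ to be $\Delta(v)\coloneqq(1+\theta)n/4-r(v)$. We have
\[r(v)\le\frac{w(v)}{|A(v)|}\cdot\frac{(1+\theta)n}2.\]
The first factor is $1/2$ if $w(v)\in\{1,2\}$, and at most $3/7$ otherwise. Hence $\Delta(v)\ge0$ for all $v\in Z_1$, and
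\begin{equation}\label{eq:otherw}
\Delta(v)\ge n/28\qquad\text{if }w(v)\notin\{1,2\}.
\end{equation}
Now $\sum_\omega x(\omega)=|Z_1|$, and $n^2|\Omega|/4\le(n/2+1)|Z|$ by \eqref{eq:room}. Expanding the square and using \eqref{eq:second} and \eqref{eq:Z1}, we obtain
\begin{equation}\label{eq:key}
\begin{split}
\sum_{\omega\in\Omega}\Big(x(\omega)-\frac n2\Big)^2+2\sum_{v\in Z_1}\Delta(v)
&\le\frac n2\big(|Z|-|Z_1|\big)+\Big(2+2t\theta n+\frac{\theta n}2\Big)|Z|\\
&\le4t\theta n|Z|.
\end{split}
\end{equation}

Call a near pair of distinct vertices $u,v\in Z_1$ \emph{regular} if one of the following holds.
\begin{enumerate}[(R1)]
\item The edge $uv$ is long, and its colour is not in $F(u)\cup F(v)$.
\item The edge $uv$ is short, directed from $v$ to $u$ say, its colour is in $F(v)$, and we have $w(v)\le2$ and $A(u)\subset A(v)$.
\end{enumerate}
The other near pairs are \emph{irregular}. An irregular pair which is not exceptional is one of the short edges counted in $r(v)$ for its tail $v$, and there are at most $28t\Delta(v)$ such pairs with tail $v$. If $w(v)\ge3$, this follows from \eqref{eq:otherw}. If $w(v)\in\{1,2\}$, then $|A(v)|\le4$, and each such pair has $A(u)\not\subset A(v)$. So $\kappa(u,v)\le\frac45|A(v)|^{-1}$, and the pair contributes at least $1/20$ to $\Delta(v)$. By \eqref{eq:key}, there are therefore at most $57t^2\theta n|Z|$ irregular pairs.

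Let $D(v)$ be the number of irregular pairs containing $v$, and for $\omega\in\Omega$ put
\[E(\omega)\coloneqq\Big(x(\omega)-\frac n2\Big)^2+\sum_{v\in Z_1\cap Z_\omega}\big(\Delta(v)+D(v)\big).\]
By \eqref{eq:crude}, $\Omega$ is non-empty and $\sum_\omega E(\omega)\le120t^2\theta n|Z|\le240t^3\theta n^2|\Omega|$. A ball of radius three contains at most $t^3$ cells. By averaging, there is $\omega_0\in\Omega$ such that
\begin{equation}\label{eq:local}
\sum_{\omega\in\Omega:\ \dist(\omega,\omega_0)\le3}E(\omega)\le240t^6\theta n^2\le t^{-3}n^2.
\end{equation}

\subsection*{Finding another block}
By \eqref{eq:local}, every $\omega\in\Omega$ within distance three of $\omega_0$ has $x(\omega)=(1/2+o(1))n$. By \eqref{eq:otherw}, only $o(n)$ vertices $v\in Z_1$ with $\sigma(v)$ in this ball have $w(v)\notin\{1,2\}$.

If $w(v)\in\{1,2\}$, then $A(v)$ is a face of the cube of dimension $w(v)$, whose directions are the colours in $F(v)$. For a face $A$ of dimension one or two, let $V_A\coloneqq\{v\in Z_1:A(v)=A\}$, and call $A$ \emph{heavy} if $|V_A|\ge n/t^2$. At most $t^2/4$ such faces contain $\omega_0$, so one of them is heavy. Inside it choose a minimal heavy face $A$, and let $w\in\{1,2\}$ be its dimension. The cells of $A$ lie in $\Omega$ and are within distance two of $\omega_0$. For $\omega\in A$ we have $x(\omega)\ge|V_A|/(2w)$, so
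\begin{equation}\label{eq:size}
|V_A|\le(w+o(1))n.
\end{equation}

By minimality, only $o(n)$ vertices $u\in Z_1$ have $A(u)\subsetneq A$. For $v\in V_A$, let $d^+(v)$ be the number of short edges directed from $v$ to $V_A$ whose colour is a direction of $A$. Then
\[\frac n4-\Delta(v)\le r(v)\le\frac{d^+(v)+D(v)+o(n)}{2w}.\]
By \eqref{eq:local}, the average of $\Delta(v)+D(v)$ over $V_A$ is at most $n/t$. So the average of $d^+(v)$ is at least $(w/2-o(1))n$. Each colour contributes at most $(1+\theta)n/2$ to it. We conclude that, for each direction $i$ of $A$,
\begin{equation}\label{eq:dense}
\text{the short edges of colour }i\text{ in }V_A\text{ have average degree at least }(1-o(1))n.
\end{equation}

Suppose first that $w=2$, and let $i,j$ be the directions of $A$. By \eqref{eq:size} and \eqref{eq:dense}, all but $o(n^2)$ pairs in $V_A$ have colour $i$ or $j$. Applying Lemma~\ref{lem:sparse}(ii) and deleting $o(n)$ vertices of low degree, we find in $V_A$ a near-clique $K$ in colour $i$ and a near-clique $L$ in colour $j$, each with $(1-o(1))n$ vertices. They share at most $0.02n+1$ vertices, and by Lemma~\ref{lem:closure} both $K^+\setminus K$ and $L^+\setminus L$ have size $o(n)$. Hence $K\setminus L^+$ and $L\setminus K^+$ are disjoint sets of size between $0.97n$ and $n$. By the definition of the closure, at most $0.06n^2$ pairs between them have colour $i$ or $j$. This is a contradiction.

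Thus $w=1$. Let $i$ be the direction of $A$. By \eqref{eq:size} and \eqref{eq:dense}, $|V_A|=(1+o(1))n$ and all but $o(n^2)$ pairs in $V_A$ have colour $i$. In particular, the vertices outside $V_A$ contribute only $o(n)$ to $x(\omega)$ for $\omega\in A$. So there are only $o(n)$ vertices $u\in Z_1$ for which $A(u)$ is a two-dimensional face containing $A$.

Delete from $V_A$ the $o(n)$ vertices $v$ which have $D(v)>0.01n$, or which send more than $0.01n$ edges of colours other than $i$ to $V_A$. Let $K$ be the remaining set. We claim that for every colour $j\ne i$ there is a set $Y$ of at most $n$ vertices, disjoint from $V_A$, in which all but at most $2t^{16}$ vertices of $K$ have at least $0.9n$ $j$-neighbours. To see this, let $A'$ be the face obtained from $A$ by changing coordinate $j$.

Suppose that some cell $\omega'\in A'$ is not in $\Omega$, and take $Y\coloneqq K(\omega')$. By \eqref{eq:blocked}, a vertex of $K$ can be attached to $Y$ only in the colours $i$ and $j$. By Claim~\ref{cl:free}(i), at most $2t^{16}$ vertices of $K$ are attached in colour $i$. Each of the others lies outside $Y^+$, so it has at least $|Y|-0.03n-qn/t^2\ge0.9n$ $j$-neighbours in $Y$.

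Suppose instead that $A'\subset\Omega$. The two cells of $A'$ are within distance three of $\omega_0$, so $\sum_{\omega\in A'}x(\omega)=(1+o(1))n$. Each vertex contributes at most one to this sum. Hence we can choose a set $Y$ of $\lceil0.95n\rceil$ vertices $u\in Z_1$ such that $A(u)$ meets $A'$ and is not a two-dimensional face containing $A$. Let $u\in Y$ and $v\in K$. The cells $\sigma(u)$ and $\sigma(v)$ differ in at most four coordinates, all of which lie in $\{i,j\}\cup F(u)$. In particular $u$ and $v$ are near. By the choice of $Y$, the pair cannot satisfy (R2) in either direction. If it satisfies (R1), then by \eqref{eq:parity} its colour is a coordinate in which the two cells differ, and this colour is not in $\{i\}\cup F(u)$, so it is $j$. Therefore $v$ has at least $|Y|-D(v)\ge0.9n$ $j$-neighbours in $Y$. This proves the claim.

After deleting at most $2qt^{16}=o(n)$ further vertices, $K$ becomes a block of colour $i$ contained in $Z$. This contradicts the maximality of $K_1,\dots,K_b$ and proves Theorem~\ref{thm:main}. \qed

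\section{Concluding remarks}
Apart from the bound $|V|\le2^t$, the order of the complete graph was used only to obtain \eqref{eq:room}. If $|V|=2^{q-1}(n-1)$, then the second part of \eqref{eq:room} still holds, so $Z$ must be empty. Thus, in the range of Theorem~\ref{thm:main}, the vertex set of every extremal colouring is partitioned by the closures of $2^{q-1}$ blocks, each closure having exactly $n-1$ vertices.

Together with the result of Day and Johnson, we now have
\[2^{\Omega(\sqrt{\log q})}\le n_0(q)\le O(q^{72}).\]
We have not optimised the exponent, and we do not determine the order of $n_0(q)$. A weaker form of \eqref{eq:BE} holds for much shorter cycles. Axenovich, Cames van Batenburg, Janzer, Michel and Rundstr\"om~\cite{ACJMR} proved that $R_q(C_{2\ell+1})\le(4\ell-2)^qq^{q/\ell}+1$, and this was refined in~\cite{MMPZ,HYC}. In these bounds the base of the exponential grows with $\ell$. The weighting argument of~\cite{ACJMR} avoids this loss if one sets aside the edges inside each distance layer instead of colouring them properly.

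\begin{proposition}\label{prop:all}
For all $q\ge1$ and all $n=2\ell+1\ge3$, we have $R_q(C_n)\le7qn\,2^q(2q)^{q/\ell}$. In particular, $R_q(C_n)=2^{q+o(q)}n$ if $q\to\infty$ and $n/\log q\to\infty$.
\end{proposition}
\begin{proof}
We first show that in a $C_n$-free graph, the edges inside the $j$th distance layer from a vertex, where $1\le j\le\ell$, can be oriented with out-degrees less than $n$. Otherwise the layer has a subgraph of minimum degree at least $n$, and hence contains a cycle with a chord, $\Theta$ say, on more than $n$ vertices. In a breadth-first search tree, let the last common ancestor of $V(\Theta)$ lie $h\le\ell$ levels above the layer. Let $S$ be the part of $V(\Theta)$ in one branch at this ancestor, and let $T$ be the rest, so that both are non-empty. By a lemma of Bondy and Simonovits, in the form given by Verstra\"ete~\cite{Ver}, $\Theta$ has $S$--$T$ paths of every length less than $|\Theta|$, unless it is bipartite with parts $S$ and $T$. In either case it has an $S$--$T$ path of odd length $n-2h$, and the tree completes this to a $C_n$.

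Now consider a $q$-edge-colouring of $K_N$ with no monochromatic $C_n$. We run a process which deletes vertices, discards edges, and deactivates colours at vertices. Initially all colours are active at all vertices. At every stage, each undiscarded edge between remaining vertices has a colour active at both ends, and the discarded edges are oriented so that each vertex has out-degree at most $n$ times its number of inactive colours. Put $\rho\coloneqq(2q)^{1/\ell}$, and give a vertex with $a$ active colours the weight $(2\rho)^{-a}$.

Suppose the total weight $W$ is at least $6qn$. The ordered pairs of vertices which are equal or form a discarded edge have product weight at most $(2qn+1)W\le W^2/2$ in total. So for some vertex $v$ and colour $i$, the undiscarded edges of colour $i$ join $v$ to a set of weight at least $W/(2q)$. Let $U_j$ be the ball of radius $j$ about $v$ in the graph of undiscarded edges of colour $i$. For some $1\le j\le\ell$, the weight of $U_{j+1}$ is at most $\rho$ times that of $U_j$. Let $S$ be the union of the even layers of $U_j$ or the union of its odd layers, whichever is heavier. Delete $U_{j+1}\setminus S$. The remaining undiscarded edges of colour $i$ at $S$ lie inside layers, so we may discard them and deactivate $i$ on $S$. This multiplies the weight of $S$ by $2\rho$, so the total weight does not decrease.

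Each step reduces the number of active colours summed over all vertices, so the process cannot continue for ever. Hence the initial weight $N(2\rho)^{-q}$ is less than $6qn$.
\end{proof}

For $n\ge q\log q$, Proposition~\ref{prop:all} is within a factor $O(q)$ of \eqref{eq:BE}. It would be interesting to decide whether $n_0(q)\le q^{1+o(1)}$.

\begin{thebibliography}{ACJMR26}

\bibitem[ACJMR26]{ACJMR}
M.~Axenovich, W.~Cames van Batenburg, O.~Janzer, L.~Michel, and M.~Rundstr\"om.
\newblock An improved upper bound for the multicolour {R}amsey number of odd cycles.
\newblock {\em Journal of Combinatorial Theory, Series B}, 179:293--298, 2026.

\bibitem[AP90]{AP}
B.~Awerbuch and D.~Peleg.
\newblock Sparse partitions.
\newblock In {\em 31st Annual Symposium on Foundations of Computer Science}, pages 503--513, 1990.

\bibitem[BE73]{BE}
J.~A. Bondy and P.~Erd\H{o}s.
\newblock Ramsey numbers for cycles in graphs.
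\newblock {\em Journal of Combinatorial Theory, Series B}, 14:46--54, 1973.

\bibitem[BGLS08]{BGLS}
P.~Balister, E.~Gy\H{o}ri, J.~Lehel, and R.~H. Schelp.
\newblock Connected graphs without long paths.
\newblock {\em Discrete Mathematics}, 308(19):4487--4494, 2008.

\bibitem[DJ17]{DJ}
A.~N. Day and J.~R. Johnson.
\newblock Multicolour {R}amsey numbers of odd cycles.
\newblock {\em Journal of Combinatorial Theory, Series B}, 124:56--63, 2017.

\bibitem[EG59]{EGa}
P.~Erd\H{o}s and T.~Gallai.
\newblock On maximal paths and circuits of graphs.
\newblock {\em Acta Mathematica Academiae Scientiarum Hungaricae}, 10:337--356, 1959.

\bibitem[EG75]{EG}
P.~Erd\H{o}s and R.~L. Graham.
\newblock On partition theorems for finite graphs.
\newblock In {\em Infinite and finite sets, Vol.~I}, Colloq. Math. Soc. J\'anos Bolyai 10, pages 515--527, 1975.

\bibitem[GH24]{GH}
A.~Gir\~ao and Z.~Hunter.
\newblock Monochromatic odd cycles in edge-coloured complete graphs.
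\newblock {\em arXiv:2412.07708}.

\bibitem[Hae79]{Haemers}
W.~Haemers.
\newblock On some problems of {L}ov\'asz concerning the {S}hannon capacity of a graph.
\newblock {\em IEEE Transactions on Information Theory}, 25:231--232, 1979.

\bibitem[Hak65]{Hakimi}
S.~L. Hakimi.
\newblock On the degrees of the vertices of a directed graph.
\newblock {\em Journal of the Franklin Institute}, 279:290--308, 1965.

\bibitem[HYC26]{HYC}
T.~Huang, J.~Yang, and Y.~Chen.
\newblock New upper bound for the {R}amsey number of odd cycles.
\newblock {\em arXiv:2608.01921}.

\bibitem[JS21]{JS}
M.~Jenssen and J.~Skokan.
\newblock Exact {R}amsey numbers of odd cycles via nonlinear optimisation.
\newblock {\em Advances in Mathematics}, 376:107444, 2021.

\bibitem[JY25]{JY}
O.~Janzer and F.~Yip.
\newblock Short monochromatic odd cycles.
\newblock {\em arXiv:2506.14910}.

\bibitem[Kop77]{Kopylov}
G.~N. Kopylov.
\newblock On maximal paths and cycles in a graph.
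\newblock {\em Soviet Mathematics Doklady}, 18:593--596, 1977.

\bibitem[KSS05]{KSS}
Y.~Kohayakawa, M.~Simonovits, and J.~Skokan.
\newblock The 3-colored {R}amsey number of odd cycles.
\newblock {\em Electronic Notes in Discrete Mathematics}, 19:397--402, 2005.

\bibitem[{\L}SS12]{LSS}
T.~{\L}uczak, M.~Simonovits, and J.~Skokan.
\newblock On the multi-colored {R}amsey numbers of cycles.
\newblock {\em Journal of Graph Theory}, 69:169--175, 2012.

\bibitem[{\L}uc99]{Luczak}
T.~{\L}uczak.
\newblock {$R(C_n,C_n,C_n)\le(4+o(1))n$}.
\newblock {\em Journal of Combinatorial Theory, Series B}, 75:174--187, 1999.

\bibitem[MMPZ26]{MMPZ}
R.~Miyazaki, E.~Mulrenin, C.~Pohoata, and M.~Zheng.
\newblock Improved {R}amsey bounds for generalized {S}chur equations.
\newblock {\em arXiv:2605.15147}.

\bibitem[P\'os63]{Posa}
L.~P\'osa.
\newblock On the circuits of finite graphs.
\newblock {\em Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.}, 8:355--361, 1963.

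\bibitem[SJ89]{SJ}
A.~Sinclair and M.~Jerrum.
\newblock Approximate counting, uniform generation and rapidly mixing {M}arkov chains.
\newblock {\em Information and Computation}, 82:93--133, 1989.

\bibitem[Ste26]{Steiner}
R.~Steiner.
\newblock Multicolor {R}amsey numbers of odd cycles are superexponential.
\newblock {\em arXiv:2608.02537}.

\bibitem[Ver00]{Ver}
J.~Verstra\"ete.
\newblock On arithmetic progressions of cycle lengths in graphs.
\newblock {\em Combinatorics, Probability and Computing}, 9:369--373, 2000.

\end{thebibliography}

\end{document}
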